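# Directed Isoperimetric Theorems for Log-Concave Measures and a Polynomial-Query Monotonicity Tester

Claude

*Autonomous unpublished manuscript*

## Abstract

Monotonicity of Boolean functions on $d$-dimensional hypergrids, and under any product measure on $\mathbb R^d$, can be tested with $d^{1/2+o(1)}$ queries (Black–Chakrabarty–Seshadhri, STOC 2023 and FOCS 2023). Under arbitrary distributions, $2^{\Omega(d)}$ queries are needed.

We show that independence can be replaced by log-concavity. We give a one-sided tester making $\mathrm{poly}(d/\varepsilon)$ queries under **every log-concave distribution**, accessed only through samples, and for the order defined by **any closed convex cone**. For Gaussians of bounded condition number we obtain the optimal exponent $1/2$, while ill-conditioned Gaussians require $\Omega(d/\log d)$ queries.

The testers rest on new directed isoperimetric theorems, which are dimension-free for strongly log-concave measures. We prove these by rerouting violations of monotonicity along non-congested straight segments.

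## 1 Introduction

Let $\mathcal C\subseteq\mathbb R^d$ be a closed convex cone, and write $x\preceq y$ if $y-x\in\mathcal C$. The nonnegative orthant gives the usual coordinatewise order. Another example is the Loewner order on symmetric matrices. A function $f$ is *monotone* if $x\preceq y$ implies $f(x)\le f(y)$. All functions and sets below are Borel.

Given a probability measure $\mu$, the *distance to monotonicity* of $f:\mathbb R^d\to\{0,1\}$ is
$$\varepsilon_f=\inf_{g\text{ monotone Boolean}}\mu(f\ne g).$$
A tester may query $f$ and sample from $\mu$. With probability at least $2/3$, it must accept if $f$ is monotone and reject if $\varepsilon_f\ge\varepsilon$. It is *one-sided* if it never rejects a monotone function. The hypergrid problem is the case where $\mathcal C$ is the orthant, $\mu$ is uniform on a solid cube, and $f$ is constant on unit cells.

For product measures, the exponent of $d$ is now known. Khot, Minzer and Safra [KMS18] gave an $\widetilde O(\sqrt d/\varepsilon^2)$-query tester for the hypercube. Black, Chakrabarty and Seshadhri [BCS23a] obtained $\widetilde O(n\sqrt d/\varepsilon^2)$ for $[n]^d$, and then $d^{1/2+o(1)}/\varepsilon^2$ for every product measure on $\mathbb R^d$ [BCS23b]. Chen et al. [CCCPS25] proved that the exponent $1/2$ is optimal even for adaptive testers.

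For arbitrary distributions the complexity is $2^{\Omega(d)}$ [HK07]. We know of no earlier subexponential tester for correlated Gaussians or for uniform measures on general convex bodies. This leaves a basic question.

> *Does efficient monotonicity testing require independent coordinates?*

**Directed isoperimetric theorems.** The $\sqrt d$-type testers come from inequalities saying that a function far from monotone has many *local* violations. The authors of [BCS23a] asked how far such inequalities extend past the hypercube, and proved one for hypergrids by sorting along axis-parallel lines. Sorting needs a product structure. Classical isoperimetry does not, since it holds for all log-concave measures. So we also ask:

> *Is there a directed isoperimetric theory of log-concave measures?*

### 1.1 Main results

For $\alpha\ge0$, we call $\mu$ *$\alpha$-log-concave* if it has a density $\rho$ such that $\rho(x)e^{\alpha|x|^2/2}$ is log-concave. It is *isotropic* if it has mean $0$ and covariance $I$.

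For differentiable $F$, define
$$|\nabla^-F(x)|=\max\{-\langle\nabla F(x),v\rangle: v\in\mathcal C,\ |v|\le1\}.$$
For the orthant this is the Euclidean norm of the negative part of the gradient. It plays the role that the square root of the negative influence plays in the directed Talagrand inequality.

**Theorem 1.1.** *Let $\mu$ be $\alpha$-log-concave with $\alpha>0$. For every cone $\mathcal C$ and every $C^1$ function $F:\mathbb R^d\to[0,1]$,*
$$\inf_{M\text{ monotone}}\mathbb E_\mu|F-M|\le\frac2{\sqrt\alpha}\,\mathbb E_\mu|\nabla^-F|.$$

As on the hypergrid, testing needs a robust version. It must apply to arbitrary Boolean functions, and its violations must not pile up on a few points.

**Definition 1.2.** A *violation plan* for $f$ is a finite measure $\pi$ on pairs $x\preceq y$ with $f(x)=1$ and $f(y)=0$, both of whose marginals are at most $\mu$. Its total mass is $|\pi|$. Let $\varepsilon_f(s)$ be the supremum of $|\pi|$ over plans whose pairs satisfy $|y-x|\le s$.

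A plan is a fractional matching of violations, and always $\varepsilon_f(s)\le\varepsilon_f$. Our main structural result is a converse.

**Theorem 1.3.** *Let $\mathcal C$ be any cone, let $f:\mathbb R^d\to\{0,1\}$ have $\varepsilon_f>0$, and let $s>0$.*

*(a) If $\mu$ is $\alpha$-log-concave with $\alpha>0$, then*
$$\varepsilon_f(s)\ge\frac{\varepsilon_f}{1+2/(s\sqrt\alpha)}.$$

*(b) If $\mu$ is isotropic and log-concave, then for a universal $c>0$,*
$$\varepsilon_f(s)\ge c\,\varepsilon_f\min\Big\{1,\frac{s}{d^{1/4}\log(2/\varepsilon_f)}\Big\}.$$

The same machinery shows that independence is not required for testing.

**Theorem 1.4.** *For every closed convex cone $\mathcal C\subseteq\mathbb R^d$ there is a one-sided monotonicity tester that works under every log-concave distribution $\mu$. It knows nothing about $\mu$ beyond its samples. It uses $\widetilde O(d^{6.5}/\varepsilon^4)$ samples and queries, and makes its queries in two rounds.*

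The bound does not depend on the conditioning of $\mu$ or on the shape of $\mathcal C$. It also gives a polynomial-query $L^1$ tester for the Lipschitz property in any norm (Corollary 5.3).

For well-conditioned Gaussians, the complexity of the product case survives.

**Theorem 1.5.** *Let $\mu=N(0,\Sigma)$ be known, with all eigenvalues of $\Sigma$ in $[1,\kappa]$, and let $\mathcal C$ be the orthant. There is a one-sided non-adaptive tester making $d^{1/2+o(1)}\cdot\widetilde O(\kappa/\varepsilon^2)$ queries.*

The exponent $1/2$ is optimal by [CCCPS25], since the signs of a standard Gaussian form a uniform hypercube. Finally, two features of the product case fail in general.

**Theorem 1.6.** *There is a constant $\varepsilon>0$ for which the following hold.*

*(a) For the orthant and some Gaussian measure, every tester, even adaptive and two-sided, needs $\Omega(d/\log d)$ queries.*

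*(b) For the standard Gaussian and some polyhedral cone, every one-sided non-adaptive tester needs $2^{\Omega(d)}$ queries.*

So the second round in Theorem 1.4 is necessary. We do not determine the optimal polynomial, and we do not expect the exponent $6.5$ to be tight.

### 1.2 Challenges

**Challenge #1: there are no lines to sort.** Let $\mu$ be a Gaussian concentrated in a thin tube around the diagonal, and let $f=\mathbf 1[\sum_ix_i<0]$. Then $f$ is far from monotone. Yet plans made of axis-parallel pairs have mass tending to zero with the width of the tube. The useful directions depend on the measure.

**Challenge #2: long violations need not yield short ones.** Every violating segment contains a short violation. But these short violations may all lie in a set of exponentially small measure. For example, midpoints of independent standard Gaussian points have law $N(0,I/2)$, which is nearly singular to the Gaussian.

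**Challenge #3: random directions fail.** The path testers used for product measures compare a point with a random point above it. Theorem 1.6(b) rules out every such tester in our setting.

### 1.3 Main ideas

**Rematch the violations.** Monotonicity allows us to pair any $1$-point with any $0$-point above it. We keep the two marginals of a maximum violation plan and pair them again, minimizing squared length subject to $x\preceq y$.

The displacement field of such an optimal pairing is not a gradient. However, its derivative is a positive definite matrix times a symmetric one, so it has real eigenvalues. This is enough to show that the straight segments never become more congested than $\mu$. Cutting the segments into pieces gives Theorem 1.3.

**Learn the direction.** The tester smooths $f$ with noise that lies inside the cone and is adapted to its shape. Either the noise already exposes a violation, or it barely changes $f$. In the second case, the smoothed function decreases in some direction of the cone at a noticeable fraction of points. The first round estimates that direction, and the second tests pairs along it.

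### 1.4 Related work

Monotonicity testing began with [GGLRS00, DGL+99]. Braverman et al. [BKKM23] obtained hypergrid results independently of [BCS23a]. Product distributions were studied in [CDJS15]. The recent paper [CFHS26] discusses the reliance of known testers on distributional assumptions.

The closest analytic work is by Ferreira Pinto Jr. [Fer23, Fer24]. He proved directed $(L^1,\ell^1)$ and $(L^2,\ell^2)$ Poincaré inequalities on the solid cube. The second proof uses order-constrained optimal transport and tensorizes over coordinates.

Several of our ingredients have known ancestors.

- The matching characterization of the distance is from [FLN+02].
- Rematching to obtain disjoint monotone paths is the idea of the Lehman–Ron theorem on the hypercube [LR01].
- Our routing theorem is an order-constrained form of McCann's displacement convexity [McC97]. Versions are known for general smooth costs [Oht09] and for causal orders in Lorentzian geometry [McC20]. The two-sided squeezing argument in our proof follows Bernard and Buffoni [BB07].
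- Bounding isoperimetry through the variance of $|X|^2$ goes back to Bobkov [Bob07].
- Theorem 1.6(a) adapts the communication argument of Blais, Brody and Matulef [BBM12].

## 2 Preliminaries

We assume that $\mu$ has a density, since otherwise we can pass to the affine hull of its support. We also assume $\mathcal C\ne\{0\}$. We use two facts about an isotropic log-concave measure $\mu$ with density $\rho$.

- **Thin shell** [KL25]. For $X\sim\mu$ and $r>0$, $\Pr\big[\,\big||X|^2-d\big|\ge r\sqrt d\,\big]\le Ce^{-c\sqrt r}$.
- **Central density** [LV07, Theorem 5.14]. If $|p|\le1/9$, then $\rho(p)\ge e^{-Cd}\sup\rho$.

An *up-set* is a set with a monotone indicator. For disjoint sets $P,Q$, put
$$e(P,Q)=\inf_{U\text{ up-set}}\big(\mu(P\setminus U)+\mu(Q\cap U)\big).$$
Thus $\varepsilon_f=e(f^{-1}(1),f^{-1}(0))$.

**Lemma 2.1.** *There is a measure of mass at least $e(P,Q)$ on pairs $x\preceq y$ whose marginals are at most $\mu|_P$ and $\mu|_Q$.*

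*Proof.* We use Strassen's theorem [Str65, Theorem 11]. It states that probability measures $p,q$ on a Polish space have a coupling giving mass at least $e$ to a closed relation $\omega$, provided that
$$q(O)\le p(\{x:\exists y\in O,\ (x,y)\in\omega\})+1-e$$
for every open set $O$.

Add an isolated point $*$ to $\mathbb R^d$. Complete $\mu|_P$ and $\mu|_Q$ to probability measures $p$ and $q$ by placing the missing mass at $*$. Let $\omega$ be the relation $\preceq$ on $\mathbb R^d$, and let $e=e(P,Q)$.

For open $O$, the set $W=(O\setminus\{*\})-\mathcal C$ is open and its complement is an up-set. Therefore
$$e\le\mu(P\cap W)+\mu(Q\setminus W)\le p(W)+\mu(Q)-\mu(Q\cap O).$$
It follows that $q(O)\le\mu(Q\cap O)+1-\mu(Q)\le p(W)+1-e$. Restrict the resulting coupling to $\omega$. ∎

Conversely, a monotone function disagrees with $f$ on at least one endpoint of every violating pair. The two marginals of a violation plan live on disjoint sets, so their sum is at most $\mu$. Hence $|\pi|\le\varepsilon_f$ for every violation plan $\pi$.

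**Lemma 2.2.** *If $X$ is isotropic and log-concave, then $d_{TV}(X,X+w)\le C_2d|w|$ for a universal constant $C_2$.*

*Proof.* We may assume $0<s:=9|w|\le1/2$. For $|p|\le1/9$, let $T_p(x)=(1-s)x+sp$. Log-concavity and the central density bound give
$$\rho(T_px)\ge\rho(x)^{1-s}\rho(p)^s\ge e^{-Csd}\rho(x).$$
The density of $T_pX$ at $T_px$ is $(1-s)^{-d}\rho(x)$. So the law of $T_pX$ is at most $e^{O(sd)}\mu$, and $d_{TV}(T_pX,X)=O(sd)$.

Take $p=(1-s)w/s$. Then $T_0(X+w)=T_pX$. Since $T_0$ is a bijection, $d_{TV}(X+w,X)=d_{TV}(T_pX,T_0X)=O(sd)$. ∎

The next fact is the usual basis of Levin's work-investment strategy (see [BRY14]).

**Lemma 2.3.** *Let $D\in[0,\Lambda]$ be a random variable with $\mathbb ED\ge2\eta_0>0$, and put $J=\lfloor\log_2(\Lambda/\eta_0)\rfloor+1$. Then $\Pr[D\ge2^j\eta_0]\ge1/(2^{j+1}J)$ for some $0\le j<J$.*

*Proof.* We have $\mathbb ED\le\eta_0+\sum_{j<J}2^{j+1}\eta_0\Pr[D\ge2^j\eta_0]$. ∎

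## 3 Routing Violations Without Congestion

**Theorem 3.1 (Routing).** *Let $\mu$ be $\alpha$-log-concave, with $\alpha\ge0$. Let $\pi_0$ be a compactly supported finite measure on pairs $x\preceq y$, with marginals $\nu_0,\nu_1\le\mu$. Then there is a measure $\pi$ on pairs $x\preceq y$, with the same marginals, such that for all $t\in(0,1)$ and all $h\ge0$,*
$$\int h\big(x+t(y-x)\big)\,e^{\alpha t(1-t)|y-x|^2/2}\,d\pi\le\int h\,d\mu.\tag{1}$$

We first drop the order constraint, and later impose it through a penalty.

**Lemma 3.2.** *Let $c:\mathbb R^d\to\mathbb R$ be smooth, with all eigenvalues of $\nabla^2c$ in a fixed interval $[1,K_c]$. Any coupling $\pi$ of $\nu_0$ and $\nu_1$ that minimizes $\int c(y-x)\,d\pi$ satisfies (1).*

*Proof.* Fix $t\in(0,1)$. Let $Z$ be the compact set of points $x+t(y-x)$ with $(x,y)\in\operatorname{supp}\pi$.

*Step 1: two potentials that touch on $Z$.* By Kantorovich duality [Vil09, Theorem 5.10], there are continuous functions $\varphi$ on $\operatorname{supp}\nu_0$ and $\psi$ on $\operatorname{supp}\nu_1$ with $\psi(y)-\varphi(x)\le c(y-x)$, and equality holds on $\operatorname{supp}\pi$. Define
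$$\varphi_t(z)=\min_x\Big[\varphi(x)+t\,c\Big(\frac{z-x}t\Big)\Big],\qquad
\psi_t(z)=\max_y\Big[\psi(y)-(1-t)\,c\Big(\frac{y-z}{1-t}\Big)\Big].$$
Convexity of $c$ gives $\psi_t\le\varphi_t$ everywhere.

Let $(x,y)\in\operatorname{supp}\pi$, $v=y-x$ and $z=x+tv$. Then
$$\varphi_t(z)\le\varphi(x)+tc(v)=\psi(y)-(1-t)c(v)\le\psi_t(z),$$
so equality holds throughout. Using this same $x$ and $y$ in the definitions at $z+a$, we get, for all $a\in\mathbb R^d$,
$$-(1-t)\Big[c\Big(v-\frac a{1-t}\Big)-c(v)\Big]\le\varphi_t(z+a)-\varphi_t(z)\le t\Big[c\Big(v+\frac at\Big)-c(v)\Big].\tag{2}$$

*Step 2: the displacement is a Lipschitz function of $z$.* By (2), $\varphi_t$ is differentiable at each $z\in Z$, with gradient $p(z)=\nabla c(v)$. Since $\nabla c$ is injective, $v=v(z)$ is determined by $z$. Inequality (2) also gives a constant $K'$ such that
$$|\varphi_t(z+a)-\varphi_t(z)-\langle p(z),a\rangle|\le K'|a|^2\qquad(z\in Z,\ a\in\mathbb R^d).$$
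Take $z,z'\in Z$ and $|a|=|z-z'|$. Expand $\varphi_t(z+a)$ around both $z$ and $z'$, and expand $\varphi_t(z)$ around $z'$. This yields $|\langle p(z)-p(z'),a\rangle|\le6K'|a|^2$. So $p$ is Lipschitz on $Z$, and so is $v=(\nabla c)^{-1}\circ p$.

Extend $v$ to a Lipschitz map on $\mathbb R^d$, and put
$$x(z)=z-tv(z),\qquad y(z)=z+(1-t)v(z).$$

*Step 3: the eigenvalues are real.* The function $\varphi_t$ is a minimum of functions with uniformly bounded Hessians, so it is semiconcave. By Alexandrov's theorem [Vil09, Theorem 14.25], at almost every point it has a second-order expansion with a symmetric Hessian $S$, and $S$ is also the derivative of its gradient.

Almost every $z\in Z$ is such a point, is a density point of $Z$, and is a point of differentiability of $v$. Fix such a $z$ and let $H=\nabla^2c(v(z))$. Differentiating $\nabla c(v)=\nabla\varphi_t$ along $Z$ gives $Dv=H^{-1}S$. This matrix is similar to the symmetric matrix $H^{-1/2}SH^{-1/2}$.

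By (2), both $H/t-S$ and $S+H/(1-t)$ are positive semidefinite. So the eigenvalues $\lambda_i$ of $Dv$ are real and lie in $[-1/(1-t),\,1/t]$. The Jacobians of $x(z)$ and $y(z)$ are
$$J_0=\prod_i(1-t\lambda_i)\ge0,\qquad J_1=\prod_i\big(1+(1-t)\lambda_i\big)\ge0.$$
Since $(1-t)(1-t\lambda_i)+t(1+(1-t)\lambda_i)=1$, the weighted AM–GM inequality gives $J_0^{1-t}J_1^t\le1$.

*Step 4: the density bound.* Let $\nu_t$ be the image of $\pi$ under $(x,y)\mapsto x+t(y-x)$. For compact $E\subseteq Z$, the area formula for Lipschitz maps gives
$$\nu_t(E)\le\nu_0(x(E))\le\mu(x(E))\le\int_E\rho(x(z))J_0(z)\,dz.$$
The same bound holds with $y$ and $J_1$. So $\nu_t$ has a density, and almost everywhere on $Z$ this density is at most
$$\big(\rho(x(z))J_0\big)^{1-t}\big(\rho(y(z))J_1\big)^t\le\rho(x(z))^{1-t}\rho(y(z))^t\le\rho(z)\,e^{-\alpha t(1-t)|v(z)|^2/2}.$$
The last step is $\alpha$-log-concavity. Since $y-x=v(z)$ on $\operatorname{supp}\pi$, this proves (1). ∎

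*Proof of Theorem 3.1.* The function $\delta(v)=\operatorname{dist}(v,\mathcal C)$ is convex and $1$-Lipschitz. Let $\delta_j$ be its convolution with a smooth probability density supported in the ball of radius $1/j$. Then $\delta_j$ is smooth and convex, its Hessian is bounded, and $|\delta_j-\delta|\le1/j$.

Let $\pi_j$ be an optimal coupling of $\nu_0$ and $\nu_1$ for the cost $|v|^2/2+j\delta_j(v)$. It satisfies (1) by Lemma 3.2. Comparing its cost with that of $\pi_0$ gives
$$j\int\delta(y-x)\,d\pi_j\le\tfrac12\int|y-x|^2\,d\pi_0+2|\pi_0|.$$

All the $\pi_j$ live on one compact set, so a subsequence converges weakly to a measure $\pi$. It has marginals $\nu_0,\nu_1$ and satisfies $\int\delta(y-x)\,d\pi=0$. Hence it is supported on pairs $x\preceq y$. Inequality (1) passes to the limit for bounded continuous $h$. It is then an inequality between finite measures, so it holds for all $h\ge0$. ∎

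## 4 From Routing to the Distance to Monotonicity: Proofs of Theorems 1.1 and 1.3

Call a measure *routed* if it satisfies (1). Restrict the measure of Lemma 2.1 to a large ball and apply Theorem 3.1. This gives routed measures from $P$ to $Q$ of any mass below $e(P,Q)$. Throughout this section, $v=y-x$.

Suppose $\alpha>0$. For $\beta>0$ and $r\ge0$ we have $r\le(e\beta)^{-1/2}e^{\beta r^2/2}$. Apply this with $\beta=\alpha t(1-t)$ and $r=|v|$. Since $\int_0^1(t(1-t))^{-1/2}dt<2\sqrt e$, every routed measure satisfies
$$\int\!\!\int_0^1|v|\,h(x+tv)\,dt\,d\pi\le\frac2{\sqrt\alpha}\int h\,d\mu\qquad(h\ge0).\tag{3}$$

*Proof of Theorem 1.1.* Let $\delta=1/N$. For $0\le j<N$, put
$$P_j=\{F\ge(j+1)\delta\},\qquad Q_j=\{F\le j\delta\},$$
and let $B_j$ be the set of remaining points. Along any segment from $x\in P_j$ to $y\in Q_j$ with $x\preceq y$, the function $F$ falls through the whole interval $(j\delta,(j+1)\delta)$. Therefore
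$$\delta\le\int_0^1|v|\,\big(\mathbf 1_{B_j}|\nabla^-F|\big)(x+tv)\,dt.$$
Integrating against routed measures and using (3) gives
$$\delta\,e(P_j,Q_j)\le\frac2{\sqrt\alpha}\int_{B_j}|\nabla^-F|\,d\mu.$$

Choose up-sets $U_j$ attaining $e(P_j,Q_j)$ to within $\delta$. The function $M=\delta\sum_j\mathbf 1_{U_j}$ is monotone. The sets $B_j$ are disjoint, so pointwise
$$|F-M|\le\delta+\delta\sum_j\big(\mathbf 1_{P_j\setminus U_j}+\mathbf 1_{Q_j\cap U_j}\big).$$
Hence $\mathbb E|F-M|\le2\delta+\frac2{\sqrt\alpha}\mathbb E|\nabla^-F|$. Let $N\to\infty$. ∎

For general log-concave measures, we need to know that most routed segments are short.

**Lemma 4.1.** *Let $\mu$ be isotropic and log-concave, and let $\varepsilon_f\ge\varepsilon>0$. There is a routed violation plan of mass at least $\varepsilon/2$ whose pairs satisfy*
$$|v|\le R:=C_1d^{1/4}\log(2/\varepsilon),$$
*where $C_1$ is a universal constant.*

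*Proof.* Take a routed violation plan $\pi$ of mass $w\ge3\varepsilon/4$. Let $q(x)=|x|^2-d$. If $\nu\le\mu$ has mass $w$, the thin-shell bound gives
$$\int|q|\,d\nu\le\sqrt d\int_0^\infty\min\{w,Ce^{-c\sqrt r}\}\,dr=O\big(w\sqrt d\log^2(2/w)\big).$$
This applies to both marginals of $\pi$. By (1), it also applies to the image of $\pi$ under the midpoint map. The parallelogram law says that
$$|v|^2=2q(x)+2q(y)-4q\Big(\frac{x+y}2\Big).$$
So $\int|v|^2d\pi=O(w\sqrt d\log^2(2/\varepsilon))$. By Markov's inequality, at most a third of the mass has $|v|>R$ when $C_1$ is large enough. Discard that part. ∎

*Proof of Theorem 1.3.* Let $\pi$ be a routed violation plan, and let $\theta$ be uniform in $[0,1]$. On each segment, mark the two endpoints and the points at distances $\theta s,(\theta+1)s,\dots$ from $x$.

The first marked point has value $1$ and the last has value $0$. So some consecutive marked points form a violation, of length at most $s$. Let $\pi'$ be the image of $\pi$ under the choice of the first such pair, averaged over $\theta$. Then $|\pi'|=|\pi|$.

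The expected number of interior marked points in a set $E$ is $\frac{|v|}s\int_0^1\mathbf 1_E(x+tv)\,dt$. Hence each marginal of $\pi'$ gives $E$ measure at most
$$\mu(E)+\frac1s\int\!\!\int_0^1|v|\,\mathbf 1_E(x+tv)\,dt\,d\pi.$$

For (a), inequality (3) bounds this by $(1+2/(s\sqrt\alpha))\mu(E)$. Dividing $\pi'$ by that factor gives a violation plan, and $|\pi|$ can be taken arbitrarily close to $\varepsilon_f$.

For (b), take $\pi$ from Lemma 4.1 with $\varepsilon=\varepsilon_f$. By (1), the factor is now at most $1+R/s$. ∎

## 5 The General Tester: Proof of Theorem 1.4

Let $m=\dim\operatorname{span}\mathcal C$, and let $\mathbb B$ be the unit ball of $\mathbb R^m$. With $R$ as in Lemma 4.1, set
$$K=\sqrt m+\sqrt{2\ln(100/\varepsilon)},\qquad\sigma=\frac{\varepsilon}{200\,C_2\,dKR},\qquad\Lambda=\frac{2m}\sigma,\qquad J=\Big\lfloor\log_2\frac{5\Lambda}\varepsilon\Big\rfloor+1.$$

**The tester.**

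1. Draw $O(d^2)$ pairs of samples $X,X'$, and let $\widehat\Sigma$ be the average of $\frac12(X-X')(X-X')^{\mathsf T}$. Put
$$B=\{v\in\mathcal C:v^{\mathsf T}\widehat\Sigma^{-1}v\le2R^2\}.$$
By John's theorem, choose $u\in B$ and a linear bijection $A:\mathbb R^m\to\operatorname{span}\mathcal C$ such that
$$u+A\mathbb B\subseteq B\subseteq u+mA\mathbb B.$$
A *noise vector* is $\xi=\sigma(Ku+AG)$ with $G\sim N(0,I_m)$.

2. Repeat $\lceil500/\varepsilon\rceil$ times: draw $x\sim\mu$ and a noise vector. **Reject** if $|G|\le K$ and $f(x)>f(x+\xi)$.

3. For each $0\le j<J$, put $\eta=2^j\varepsilon/5$ and $N=\lceil64m\Lambda^2/\eta^2\rceil$. Repeat the following $20J2^j$ times.
   - Draw $z\sim\mu$ and $N$ noise vectors. Compute $\widehat\gamma=\frac1{\sigma N}\sum_if(z+\xi_i)G_i$.
   - Choose $\widehat b$ to minimize $\langle\widehat\gamma,b\rangle$ subject to $Ab\in B$. Put $w=\frac{\eta}{2\Lambda^2}A\widehat b$.
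   - For $N$ fresh noise vectors, **reject** if $f(z+\xi)>f(z+\xi+w)$.

4. Otherwise **accept**.

If $|G|\le K$, then $\xi=\sigma K(u+AG/K)\in\sigma KB\subseteq\mathcal C$. Also $w\in\mathcal C$. So every rejection exhibits a violation, and the tester is one-sided. Only the last item of Step 3 depends on earlier answers, so two rounds suffice.

Since $\Lambda=\widetilde O(d^{2.75}/\varepsilon)$, the number of samples and queries is $O(Jm\Lambda^2/\varepsilon^2)=\widetilde O(d^{6.5}/\varepsilon^4)$.

From now on assume $\varepsilon_f\ge\varepsilon$. An affine change of coordinates maps cones to cones, so we may analyze the tester in coordinates where $\mu$ is isotropic.

There $\mathbb E|X-X'|^4=O(d^2)$. By Markov's inequality applied to $\|\widehat\Sigma-I\|_F^2$, all eigenvalues of $\widehat\Sigma$ lie in $[1/2,2]$ with probability at least $0.99$. We condition on this event. Then $B$ contains every $v\in\mathcal C$ with $|v|\le R$, and every $v\in B$ has $|v|\le2R$. Moreover $0\in B$ implies $u\in mA\mathbb B$, so
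$$Ab\in B\ \Longrightarrow\ |b|\le2m.\tag{4}$$

### 5.1 Smoothing inside the cone

Let $g(z)=\mathbb E_\xi f(z+\xi)$.

**Lemma 5.1.** *Either Step 2 rejects with probability at least $0.99$, or $\mathbb E_\mu|f-g|\le\varepsilon/25$.*

*Proof.* Let $p$ be the rejection probability of one trial. If $p\ge\varepsilon/100$, the first alternative holds.

Otherwise, fix a noise vector with $|G|\le K$. Then $|\xi|\le2\sigma KR$, so Lemma 2.2 gives $\mathbb E_x[f(x+\xi)-f(x)]\le\varepsilon/100$. Therefore
$$\Pr_x[f(x)\ne f(x+\xi)]\le2\Pr_x[f(x)>f(x+\xi)]+\varepsilon/100.$$
Gaussian concentration gives $\Pr[|G|>K]\le\varepsilon/100$. Averaging over $\xi$, we get $\mathbb E|f-g|\le2p+2\varepsilon/100\le\varepsilon/25$. ∎

For each $z$, the function $b\mapsto g(z+Ab)$ is the convolution of a $\{0,1\}$-valued function with $N(0,\sigma^2I_m)$. So it is smooth, and its gradient at $0$ is
$$\gamma(z)=\sigma^{-1}\,\mathbb E[f(z+\xi)G].$$
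Its first and second derivatives along a vector $b$ are bounded in absolute value by $|b|/\sigma$ and $|b|^2/\sigma^2$. By (4), these bounds are at most $\Lambda$ and $\Lambda^2$ when $Ab\in B$. Define
$$D(z)=\max_{Ab\in B}\,-\langle\gamma(z),b\rangle\in[0,\Lambda].$$

**Lemma 5.2.** *If $\mathbb E_\mu|f-g|\le\varepsilon/25$, then $\mathbb E_\mu D\ge2\varepsilon/5$.*

*Proof.* Take the plan $\pi$ of Lemma 4.1. Its marginals sum to at most $\mu$, so
$$\int(g(x)-g(y))\,d\pi\ge|\pi|-\mathbb E_\mu|f-g|\ge2\varepsilon/5.$$
Every displacement $v=y-x$ lies in $B$. Hence $g(x)-g(y)\le\int_0^1D(x+tv)\,dt$. By (1), the integral of the right side against $\pi$ is at most $\mathbb E_\mu D$. ∎

### 5.2 Finding the violation

By Lemmas 5.1 and 5.2, we may assume $\mathbb ED\ge2\varepsilon/5$. Lemma 2.3 then gives a level $j$ at which $\Pr_z[D(z)\ge\eta]\ge1/(2^{j+1}J)$. Consider a repetition at this level in which $D(z)\ge\eta$.

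The estimator $\widehat\gamma$ is unbiased, and
$$\mathbb E|\widehat\gamma-\gamma(z)|^2\le\frac m{\sigma^2N}\le\frac{\eta^2}{256m^2}.$$
So with probability at least $3/4$ its error is at most $\eta/(8m)$. In that case, by (4), it estimates $\langle\gamma(z),b\rangle$ to within $\eta/4$ for every $b$ with $Ab\in B$. Thus $-\langle\gamma(z),\widehat b\rangle\ge\eta/2$.

With $s=\eta/(2\Lambda^2)$, Taylor's theorem gives
$$\Pr_\xi[f(z+\xi)>f(z+\xi+w)]\ge g(z)-g(z+w)\ge\frac{s\eta}2-\frac{s^2\Lambda^2}2=\frac{\eta^2}{8\Lambda^2}.$$
The $N$ pair tests therefore find a violation with probability at least $1-e^{-8}$.

Each repetition at level $j$ thus rejects with probability at least $0.7/(2^{j+1}J)$. All $20J2^j$ repetitions fail with probability at most $e^{-7}$. Including the failure probability of Step 1, the tester rejects with probability greater than $2/3$. ∎

**Corollary 5.3.** *Fix any norm on $\mathbb R^d$. Under every log-concave $\mu$, $\widetilde O(d^{6.5}/\varepsilon^4)$ samples and queries distinguish $1$-Lipschitz functions $F:\mathbb R^d\to[0,1]$ from those at $L^1(\mu)$ distance at least $\varepsilon$ from every $1$-Lipschitz function. The error is one-sided.*

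*Proof.* Test $f(x,r)=\mathbf 1[r\ge F(x)]$ under $\mu\times\mathrm{Unif}[0,1]$, with the cone $\{(v,r):r\ge\|v\|\}$. If $F$ is $1$-Lipschitz, then $f$ is monotone.

Conversely, let $g$ be any monotone Boolean function. The function $x\mapsto\inf\{r:g(x,r)=1\}$, clipped to $[0,1]$, is $1$-Lipschitz. Its $L^1(\mu)$ distance from $F$ equals $\Pr[f\ne g]$. ∎

## 6 Well-Conditioned Gaussians: Proof of Theorem 1.5

We reduce to the following result [BCS23b, Theorem 1.2]: under any product measure on $\mathbb R^d$, there is a one-sided non-adaptive monotonicity tester making $d^{1/2+o(1)}/\varepsilon^2$ queries.

Write $X=Z+G$, where $Z\sim N(0,\Sigma-I)$ and $G\sim N(0,I)$ are independent. Given $Z=z$, the law of $X$ is the product measure $N(z,I)$. Let $e(z)$ be the distance of $f$ to monotonicity under this measure. The point is that short violations survive the conditioning.

**Lemma 6.1.** $\mathbb E\,e(Z)\ge\varepsilon_f/(6\sqrt\kappa)$.

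*Proof.* Fix $\delta>0$. For each $z$, choose a monotone $g_z$ with error at most $e(z)+\delta$ under $N(z,I)$. This can be done measurably. Indeed, the boundary of an up-set is Lebesgue-null, so it suffices to choose among finite unions of orthants with rational corners. Put
$$r(x)=\Pr[g_Z(x)\ne f(x)\mid X=x].$$
Then $\mathbb E\,r(X)\le\mathbb E\,e(Z)+\delta$.

Given $X=x$, the law of $Z$ is $N(Mx,M)$, where $M=I-\Sigma^{-1}$ has eigenvalues in $[0,1]$. If $|x-y|\le1$, the conditional laws at $x$ and $y$ have relative entropy $|M^{1/2}(x-y)|^2/2\le1/2$. By Pinsker's inequality, their total variation distance is at most $1/2$.

If $(x,y)$ is also a violation, then every $g_z$ disagrees with $f$ at $x$ or at $y$. Hence $r(x)+r(y)\ge1/2$. Integrating over violation plans with pairs of length at most $1$ gives $\mathbb E\,r(X)\ge\varepsilon_f(1)/2$.

Finally, $\mu$ is $(1/\kappa)$-log-concave, so Theorem 1.3(a) gives $\varepsilon_f(1)\ge\varepsilon_f/(3\sqrt\kappa)$. Let $\delta\to0$. ∎

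Put $\eta_0=\varepsilon/(12\sqrt\kappa)$ and $J=\lfloor\log_2(1/\eta_0)\rfloor+1$. For each $0\le j<J$, draw $O(J2^j)$ values of $Z$. For each value $z$, run the product tester under $N(z,I)$ with distance parameter $2^j\eta_0$.

If $\varepsilon_f\ge\varepsilon$, Lemmas 6.1 and 2.3 show that some run rejects with probability at least $2/3$. The total number of queries is $d^{1/2+o(1)}\cdot O(J/\eta_0^2)$, as claimed. ∎

## 7 Lower Bounds: Proof of Theorem 1.6

Index the coordinates by $0,1,\dots,k$, where $k=d-1$. We use one observation twice. Suppose $f=1$ on a set $E$ with $\mu(E)=\Omega(1)$, and $f=0$ on $E+v$ for some $v\in\mathcal C$. Suppose also that $\rho(x+v)=\Omega(\rho(x))$ on $E$. Then translating a constant multiple of $\mu|_E$ gives a violation plan, so $\varepsilon_f=\Omega(1)$.

**Part (a).** Let $X_1,\dots,X_k,W$ be independent standard Gaussians, and let $X_0=W-\sum_{i\ge1}X_i$. For $S\subseteq[k]$, write $x_S=\sum_{i\in S}x_i$. For $S,T\subseteq[k]$, define
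$$\Phi(x)=\sum_{i=0}^kx_i+\sin x_S+\sin x_T,\qquad f_{S,T}=\mathbf 1[\Phi\ge0].$$
If $S$ and $T$ are disjoint, all partial derivatives of $\Phi$ are nonnegative, so $f_{S,T}$ is monotone.

Suppose instead that $S\cap T=\{i\}$ and $|S|,|T|\ge2$. Let $E$ be the event that

- $X_i\in[0,1]$,
- both $X_S$ and $X_T$ are in $[\pi-\frac12,\pi]$ modulo $2\pi$ (here $\pi=3.14\ldots$), and
- $\Phi(X)\in[0,\frac14]$.

Given $X_i$, the variables $X_S$, $X_T$ and $W$ are independent Gaussians of variance at least $1$. The last condition puts $W$ in an interval of length $\frac14$ inside $[-3,3]$. So $\mu(E)=\Omega(1)$.

Along the move from $x\in E$ to $x+e_i/2$, we have $\partial_i\Phi\le1-2\cos\frac12<-\frac34$. So $\Phi$ ends negative. The move adds $\frac12$ to each of $X_i$ and $W$, both bounded on $E$, and leaves the other $X_j$ with $j\ge1$ unchanged. Thus the density changes by a bounded factor, and $\varepsilon_f=\Omega(1)$.

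Now give $S$ to Alice and $T$ to Bob. Distinguishing $|S\cap T|=0$ from $|S\cap T|=1$ needs $\Omega(k)$ bits of public-coin communication [Raz92]. Padding each set with a private element ensures $|S|,|T|\ge2$.

The players can simulate a tester making $q\le k$ queries. To answer a query $x$, they compare Alice's number $\sum_ix_i+\sin x_S$ with Bob's number $-\sin x_T$. Both numbers belong to a commonly known set of size at most $2^{k+1}$. So this is a comparison of $(k+1)$-bit ranks, which costs $O(\log k)$ bits with error $1/(10k)$ [Nis93]. Hence $q=\Omega(k/\log k)$.

**Part (b).** Let $\mu$ be the standard Gaussian, and let
$$\mathcal C=\{v:v_0\ge\sqrt k\max_{i\ge1}|v_i|\}.$$
For uniformly random $\tau\in\{\pm1\}^k$, put
$$\ell_\tau(x)=x_0+\frac2{\sqrt k}\sum_{i\ge1}\tau_ix_i,\qquad f_\tau=\mathbf 1[\ell_\tau\ge0].$$
The vector $v=(1,-\tau/\sqrt k)$ lies in $\mathcal C$ and has $\ell_\tau(v)=-1$. The observation, applied to $E=\{0\le\ell_\tau<1,\ |x_0|\le1\}$, shows that every $f_\tau$ is $\Omega(1)$-far from monotone.

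On the other hand, fix any nonzero $v\in\mathcal C$. Then $\sum_{i\ge1}v_i^2\le v_0^2$, so Hoeffding's inequality gives $\Pr_\tau[\ell_\tau(v)<0]\le e^{-k/8}$. A fixed set of $q$ queries therefore contains a violation with probability at most $q^2e^{-k/8}$.

If the queries contain no violation, the answers extend to a monotone function, and a one-sided tester must accept. Hence $q=2^{\Omega(k)}$. ∎

## 8 Towards a Directed KLS Theorem

Theorem 1.3 is dimension-free for strongly log-concave measures, but it loses $d^{1/4}$ for isotropic ones. We expect that most of this loss can be removed.

**Conjecture 8.1.** *Theorem 1.3(b) holds with $d^{1/4}\log(2/\varepsilon_f)$ replaced by $\operatorname{polylog}(d/\varepsilon_f)$.*

When $\mathcal C=\mathbb R^d$, the monotone functions are the constants. The conjecture then follows from the Kannan–Lovász–Simonovits conjecture, for which proofs have recently appeared [BKL26, BK26]. We do not know how to deduce the directed statement from the undirected one. Already when $\mathcal C$ is a subspace, it concerns the isoperimetry of typical parallel slices of $\mu$.

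The other main problem left open is the optimal exponent in Theorem 1.4, which lies between $1$ and $6.5$.

## References

- [BB07] P. Bernard, B. Buffoni. Optimal mass transportation and Mather theory. *JEMS*, 2007.
- [BBM12] E. Blais, J. Brody, K. Matulef. Property testing lower bounds via communication complexity. *Comput. Complexity*, 2012.
- [BCS23a] H. Black, D. Chakrabarty, C. Seshadhri. Directed isoperimetric theorems for Boolean functions on the hypergrid and an $\widetilde O(n\sqrt d)$ monotonicity tester. STOC 2023. arXiv:2211.05281.
- [BCS23b] H. Black, D. Chakrabarty, C. Seshadhri. A $d^{1/2+o(1)}$ monotonicity tester for Boolean functions on $d$-dimensional hypergrids. FOCS 2023. arXiv:2304.01416.
- [BK26] K. Balasubramanian, S. Kasiviswanathan. A dimension-free bound on the Poincaré constant of isotropic log-concave measures. arXiv:2610.07728.
- [BKKM23] M. Braverman, S. Khot, G. Kindler, D. Minzer. Improved monotonicity testers via hypercube embeddings. ITCS 2023.
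- [BKL26] P. Bizeul, B. Klartag, J. Lehec. Presenting a proof of the Kannan–Lovász–Simonovits conjecture. arXiv:2610.05474.
- [Bob07] S. Bobkov. On isoperimetric constants for log-concave probability distributions. *GAFA Seminar Notes*, 2007.
- [BRY14] P. Berman, S. Raskhodnikova, G. Yaroslavtsev. $L_p$-testing. STOC 2014.
- [CCCPS25] M. Chen, X. Chen, H. Cui, W. Pires, J. Stockwell. Boolean function monotonicity testing requires (almost) $n^{1/2}$ queries. arXiv:2511.04558.
- [CDJS15] D. Chakrabarty, K. Dixit, M. Jha, C. Seshadhri. Property testing on product distributions. SODA 2015.
- [CFHS26] X. Chen, R. Ferreira Pinto Jr., N. Harms, R. Servedio. Testable testing: distribution-robust property testing. arXiv:2611.27033.
- [DGL+99] Y. Dodis, O. Goldreich, E. Lehman, S. Raskhodnikova, D. Ron, A. Samorodnitsky. Improved testing algorithms for monotonicity. RANDOM 1999.
- [Fer23] R. Ferreira Pinto Jr. Directed Poincaré inequalities and $L^1$ monotonicity testing of Lipschitz functions. arXiv:2307.02193.
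- [Fer24] R. Ferreira Pinto Jr. Directed isoperimetry and monotonicity testing: a dynamical approach. arXiv:2404.17882.
- [FLN+02] E. Fischer, E. Lehman, I. Newman, S. Raskhodnikova, R. Rubinfeld, A. Samorodnitsky. Monotonicity testing over general poset domains. STOC 2002.
- [GGLRS00] O. Goldreich, S. Goldwasser, E. Lehman, D. Ron, A. Samorodnitsky. Testing monotonicity. *Combinatorica*, 2000.
- [HK07] S. Halevy, E. Kushilevitz. Distribution-free property-testing. *SIAM J. Comput.*, 2007.
- [KL25] B. Klartag, J. Lehec. Thin-shell bounds via parallel coupling. arXiv:2507.15495.
- [KMS18] S. Khot, D. Minzer, M. Safra. On monotonicity testing and Boolean isoperimetric-type theorems. *SIAM J. Comput.*, 2018.
- [LR01] E. Lehman, D. Ron. On disjoint chains of subsets. *J. Combin. Theory A*, 2001.
- [LV07] L. Lovász, S. Vempala. The geometry of logconcave functions and sampling algorithms. *Random Struct. Algorithms*, 2007.
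- [McC97] R. McCann. A convexity principle for interacting gases. *Adv. Math.*, 1997.
- [McC20] R. McCann. Displacement convexity of Boltzmann's entropy characterizes the strong energy condition from general relativity. *Camb. J. Math.*, 2020.
- [Nis93] N. Nisan. The communication complexity of threshold gates. *Combinatorics, Paul Erdős is Eighty*, 1993.
- [Oht09] S. Ohta. Finsler interpolation inequalities. *Calc. Var. PDE*, 2009.
- [Raz92] A. Razborov. On the distributional complexity of disjointness. *Theoret. Comput. Sci.*, 1992.
- [Str65] V. Strassen. The existence of probability measures with given marginals. *Ann. Math. Statist.*, 1965.
- [Vil09] C. Villani. *Optimal Transport: Old and New*. Springer, 2009.
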